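\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\frb}{\mathfrak{b}}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\frh}{\mathfrak{h}}
\newcommand{\frk}{\mathfrak{k}}
\newcommand{\frl}{\mathfrak{l}}
\newcommand{\frp}{\mathfrak{p}}
\newcommand{\frq}{\mathfrak{q}}
\newcommand{\fru}{\mathfrak{u}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\caB}{\mathcal{B}}
\newcommand{\caC}{\mathcal{C}}
\newcommand{\caD}{\mathcal{D}}
\newcommand{\caG}{\mathcal{G}}
\newcommand{\caH}{\mathcal{H}}
\newcommand{\caK}{\mathcal{K}}
\newcommand{\caL}{\mathcal{L}}
\newcommand{\caM}{\mathcal{M}}
\newcommand{\caN}{\mathcal{N}}
\newcommand{\caO}{\mathcal{O}}
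\newcommand{\caP}{\mathcal{P}}
\newcommand{\caV}{\mathcal{V}}
\newcommand{\tg}{\widetilde{\frg}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\MHM}{\operatorname{MHM}}
\newcommand{\DI}{\operatorname{DI}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

\title{A unitarity criterion for cohomologically induced modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Z$ be an irreducible module with real infinitesimal character in the weakly good range, and suppose that the cohomologically induced module $\caL_S(Z)$ is non-zero. We prove that $\caL_S(Z)$ is unitary if and only if $Z$ is, and that the bottom layer decides this. The result holds for all real reductive groups, linear or not. It supplies the converse of Vogan's unitarizability theorem on the walls, and proves a conjecture of Dong without its hypothesis on the infinitesimal character. As an application, the unitary dual is parametrized by the fully supported unitary representations of Levi subgroups, and Dong's count of the strings in the Dirac series becomes unconditional. The main tool is a global generation theorem for Hodge filtrations on partial flag varieties. We also disprove, for a disconnected group, Dong's conjecture on cancellation in Dirac cohomology.
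\end{abstract}

\maketitle

\section{Introduction}

Vogan proved in \cite{Vog84} that cohomological induction preserves unitarity in the weakly good range, and that it preserves non-unitarity in the good range. The second statement leaves out the walls. However, the walls are where one lands on writing an irreducible module as induced from the smallest possible Levi subgroup. The first aim of this paper is to prove the second statement there.

Let $G$ be a finite cover of an open subgroup of the group of real points of a connected complex reductive group. Let $\theta$ be a Cartan involution, $K$ the corresponding maximal compact subgroup, and $\frg=\frk\oplus\frp$ the complexified Cartan decomposition. Let $\frq=\frl\oplus\fru$ be a $\theta$-stable parabolic subalgebra with opposite $\overline{\frq}=\frl\oplus\overline{\fru}$. Put $L=N_G(\frq)$ and $S=\dim(\fru\cap\frk)$. We normalize the cohomological induction functor $\caL_S$ as in \cite{KV}.

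Let $Z$ be an irreducible $(\frl,L\cap K)$-module with real infinitesimal character $\lambda_L$. It is \emph{weakly good} if
\begin{equation}\label{weakly-good}
\langle \lambda_L+\rho(\fru),\alpha^\vee\rangle\geq 0,\quad \forall \alpha\in\Delta(\fru),
\end{equation}
and \emph{good} if these inequalities are strict. An $L\cap K$-type $E$ is in the \emph{bottom layer} if $E\otimes\bigwedge^{\rm top}(\fru\cap\frp)$ occurs in the $\overline{\fru}\cap\frk$-coinvariants of some $K$-type. For connected $G$, this says that the highest weight of $E$ plus $2\rho(\fru\cap\frp)$ is dominant for $K$.

\begin{thm}\label{thm-main}
Let $Z$ be an irreducible weakly good $(\frl,L\cap K)$-module with real infinitesimal character. Assume that $\caL_S(Z)\neq0$. Then the following are equivalent.
\begin{itemize}
\item[(i)] $Z$ is unitary.
\item[(ii)] $\caL_S(Z)$ is unitary.
\item[(iii)] $Z$ has a non-zero invariant Hermitian form which is definite on the sum of its bottom layer $L\cap K$-types.
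\end{itemize}
\end{thm}

\begin{rmk}\label{rmk-main}
(a) The implication (i)$\Rightarrow$(ii), and (ii)$\Rightarrow$(i) for good $Z$, are Theorem 1.3 of \cite{Vog84}. The bottom layer test goes back to Speh and Vogan \cite{SpV}; see also \cite[Chapter VI]{KV}. It is normally used as a necessary condition for unitarity. Here it is also sufficient.

\smallskip

\noindent (b) The converse fails for general admissible $Z$, since $\caL_S$ can kill a non-unitary module on a wall. This is also the difficulty for irreducible $Z$. The negative part of its signature is a combination of tempered $L\cap K$-characters, and one has to exclude that $\caL_S$ kills all of them.

\smallskip

\noindent (c) The equivalence of (i) and (ii) in the weakly good range is quoted in the introduction of \cite{DM1}, with a reference to Theorem 1.3 of \cite{Vog84}. That theorem gives the converse only in the good range. The main theorem of \cite{DM1} does not depend on this point.
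\end{rmk}

Every irreducible $(\frg,K)$-module $\pi$ with real infinitesimal character has a \emph{support}, which is a set of simple roots. It determines a $\theta$-stable parabolic subalgebra $\frq(x)$ and a fully supported weakly good module $\pi_{L(x)}$ from which $\pi$ is induced. See Section \ref{sec-coho-ind}. Conjecture 2.6 of Dong \cite{D} asserts that $\pi_{L(x)}$ is unitary if $\pi$ is unitary and its infinitesimal character satisfies the Huang--Pand\v zi\'c condition. Dong supported it by calculations in exceptional groups. Our next result proves it, with no need for that condition. Part (ii) combines this with the FPP theorem of Davis and Mason-Brown \cite{DM1}.

\begin{thm}\label{thm-dual}
Let $\pi$ be an irreducible $(\frg,K)$-module with real dominant infinitesimal character $\Lambda$.
\begin{itemize}
\item[(i)] The module $\pi$ is unitary if and only if $\pi_{L(x)}$ is unitary. Hence $(\frq,Z)\mapsto\caL_S(Z)$ is a bijection from the $K$-conjugacy classes of pairs in which $Z$ is irreducible, unitary, fully supported and weakly good, with real infinitesimal character and $\caL_S(Z)\neq0$, onto the irreducible unitary $(\frg,K)$-modules with real infinitesimal character.
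\item[(ii)] If $\pi$ is unitary, then $0\leq\langle\Lambda,\alpha^\vee\rangle\leq1$ for every $\alpha$ in its support.
\end{itemize}
In particular, both hypotheses of the formula in \cite[Section 5]{D} for the number of strings in the Dirac series hold for every group considered there.
\end{thm}

We deduce Theorem \ref{thm-main} from a geometric statement. Following the program of Schmid and Vilonen \cite{SV}, Davis and Vilonen \cite{DV} showed that unitarity can be read off from the Hodge filtration. They also showed that this filtration is globally generated on the full flag variety $\caB$. We need generation on partial flag varieties, which is stronger.

\begin{thm}\label{thm-generation}
Let $\lambda$ be real and dominant, and let $\caM$ be a mixed Hodge $\caD_\lambda$-module on $\caB$ whose underlying $\caD_\lambda$-module is generated by global sections. Let $\pi_I:\caB\to\caP_I$ be the projection to any partial flag variety. Then $\pi_{I*}\Gr^F_p\caM$ is a globally generated $\caO_{\caP_I}$-module for every $p$.
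\end{thm}

The proof uses the reflection functors of Bezrukavnikov, Mirkovi\'c and Riche \cite{BM,BR}. It also uses the relation between intertwining functors and Hodge filtrations, which goes back to Tanisaki \cite{Ta} and is developed in \cite{DM2}.

Finally, we turn to the other conjecture of \cite{D}. Let $G$ be the group of real points of a connected complex simple group, and assume that it has equal rank. Write $H_D^{\pm}(\pi)$ for the even and odd parts of Dirac cohomology, and $\DI(\pi)=H_D^+(\pi)-H_D^-(\pi)$ for the Dirac index. Conjecture 1.4 of \cite{D} asserts that for irreducible unitary $\pi$, the index vanishes as soon as the two parts share a $\widetilde K$-type.

\begin{thm}\label{thm-cancellation}
Let $G$ be the group of real points of the split adjoint group of type $C_7$. There is an irreducible unitary $(\frg,K)$-module $\pi$ such that
$$
\Hom_{\widetilde K}(H_D^+(\pi),H_D^-(\pi))\neq0\quad\text{and}\quad \DI(\pi)\neq0.
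$$
\end{thm}

This group has two connected components, and we do not decide the conjecture for connected groups. Nor do we classify the fully supported unitary representations to which Theorem \ref{thm-dual} reduces the unitary dual.

The paper is organized as follows. Section 2 recalls the results of \cite{DV} that we use. Section 3 studies reflection functors, and Theorem \ref{thm-generation} is proven in Section 4. We deduce Theorem \ref{thm-main} in Section 5 and Theorem \ref{thm-dual} in Section 6. Section 7 contains the proof of Theorem \ref{thm-cancellation}.

\section{Preliminaries}

We keep the notation of the introduction. When $K$ acts on a variety, it stands for its complexification.

\subsection{Hodge modules on the flag variety}
We follow the conventions of \cite{DV}. Let $\frh$ be the abstract Cartan subalgebra, $W$ the Weyl group, $\Pi$ the set of simple roots, and $\varpi_\alpha$ the fundamental weights. Dominant integral weights $\mu$ correspond to globally generated line bundles $\caO(\mu)$ on $\caB$, and $\caD_{\mu+\rho}$ is the sheaf of differential operators on $\caO(\mu)$. For $I\subseteq\Pi$, let $\caP_I$ be the variety of parabolic subalgebras whose Levi factor has simple roots $I$, and let $W_I$ be the corresponding subgroup of $W$.

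For real $\lambda$, let $\MHM(\caD_\lambda)$ be the category of mixed Hodge $\caD_\lambda$-modules. We call $\lambda$ the \emph{twist} of its objects. An object $\caM$ has a Hodge filtration $F_\bullet\caM$, and $\Gr\caM=\Gr^F\caM$ is a graded coherent sheaf on $T^*\caB$. Morphisms are strict, so $\Gr$ is exact. We ignore overall shifts in the numbering of $F_\bullet$.

\begin{thm}\label{thm-DV-vanishing}
{\rm (\cite{DV}, Theorems 1.3 and 1.6; see also \cite[Section 2.3]{DM1})}
Let $\lambda$ be real and dominant, and $\caM\in\MHM(\caD_\lambda)$.
\begin{itemize}
\item[(i)] $H^i(\caB,F_p\caM)=0$ for all $i>0$ and all $p$.
\item[(ii)] If $\caM$ is generated by global sections, then each $F_p\caM$ is a globally generated $\caO_\caB$-module.
\end{itemize}
\end{thm}

The hypothesis of (ii) always holds when $\lambda$ is regular, by the Beilinson--Bernstein theorem. Applying (i) to the tensor products of $\caM$ with ample line bundles from $\caP_I$ gives
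\begin{equation}\label{relative-vanishing}
R^i\pi_{I*}\Gr\caM=0\quad (i>0).
\end{equation}
So $\caM\mapsto\pi_{I*}\Gr\caM$ is exact on $\MHM(\caD_\lambda)$ for dominant $\lambda$.

\begin{thm}\label{thm-DV-semi}
{\rm (\cite{DV}, Theorem 1.1 and Section 3)}
Let $f$ be a non-zero section of $\caO(\varphi)$, and let $j$ be the inclusion of the complement of its zero locus. For $\caM\in\MHM(\caD_\lambda)$ and $s\in\bbR$, the modules $j_!f^sj^*\caM$ and $j_*f^sj^*\caM$ have twist $\lambda+s\varphi$. For small $\epsilon>0$,
$$
\Gr j_!f^{s-\epsilon}j^*\caM\cong\Gr j_!f^{s}j^*\caM,\qquad
\Gr j_*f^{s+\epsilon}j^*\caM\cong\Gr j_*f^{s}j^*\caM.
$$
\end{thm}

Let $X$ be an irreducible $(\frg,K)$-module with real dominant infinitesimal character $\lambda$. Then $X=\Gamma(\caM)$ for a unique irreducible $K$-equivariant $\caD_\lambda$-module $\caM$. This $\caM$ is generated by global sections and underlies a Hodge module, unique up to shift. Put $F_pX=\Gamma(F_p\caM)$. By Theorem \ref{thm-DV-vanishing}(i), we have $\Gr X=\Gamma(\Gr\caM)$. It is a finitely generated graded $S(\frg)$-module on which $\frk$ acts by zero.

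The module $X$ is Hermitian if and only if $\theta^*\caM\cong\caM$ equivariantly; see \cite[Section 2.3]{DM1}. In that case $\theta$ acts on $X$ by an involution, unique up to sign, which preserves $F_\bullet X$. Write
$$
\Gr X=\Gr^+X\oplus\Gr^-X,
$$
where $\theta$ acts on the degree $p$ part of $\Gr^\pm X$ by $\pm(-1)^p$. Both summands are stable under $K$ and $S(\frp)$, because $\frp$ raises the degree by one and anticommutes with $\theta$.

\begin{thm}\label{thm-DV-unitary}
{\rm (\cite{DV}, Theorems 1.8 and 1.9)}
Let $X$ be Hermitian as above. Up to one overall sign, the signature of the invariant form on each $K$-isotypic component is given by the dimensions of that component in $\Gr^+X$ and in $\Gr^-X$. In particular, $X$ is unitary if and only if $\Gr^+X$ or $\Gr^-X$ is zero.
\end{thm}

\subsection{Cohomological induction and support}\label{sec-coho-ind}
Let $y\in\caP_I$ be the point corresponding to $\overline{\frq}$. Its orbit $C=K\cdot y$ is closed and is fixed pointwise by $\theta$. The fiber $\caB_L=\pi_I^{-1}(y)$ is the flag variety of $\frl$. Let $i$ be the inclusion of $\pi_I^{-1}(C)$ in $\caB$.

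Let $Z$ be as in \eqref{weakly-good}, with $\lambda_L$ dominant for $\frl$. Then $\lambda=\lambda_L+\rho(\fru)$ is dominant. Write $Z=\Gamma(\caB_L,\caM_L)$ with $\caM_L$ irreducible. There is a unique $K$-equivariant twisted $\caD$-module $\caM'$ on $\pi_I^{-1}(C)$ which restricts to $\caM_L$. The $\caD_\lambda$-module $\caM=i_*\caM'$ is irreducible, and
\begin{equation}\label{duality}
\Gamma(\caB,\caM)=\caL_S(Z).
\end{equation}
See \cite[Proposition 8.4]{DV} and \cite[Section 2.2]{DM1}. Conversely, every irreducible $K$-equivariant $\caM$ which is supported on $\pi_I^{-1}(C)$ and has non-zero global sections arises from a unique $Z$.

Now let $\pi=\Gamma(\caM)$ be irreducible, and let $x$ be the dense $K$-orbit in the support of $\caM$. For $\frb\in x$, let $w\in W$ be the relative position of $\frb$ and $\theta\frb$. The \emph{support} of $\pi$ is the set $I$ of simple roots occurring in a reduced expression of $w$. It is the smallest $I$ such that $\pi_I(x)$ consists of $\theta$-stable parabolic subalgebras. The construction above, applied to this $I$, gives $\frq(x)$ and $\pi_{L(x)}$. We say that $\pi$ is \emph{fully supported} if $I=\Pi$. By minimality, $\pi_{L(x)}$ is fully supported. For linear groups these are the notions used in \cite[Section 2.2]{D}.

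\section{Reflection functors}

In this section and the next, only $\frg$ matters. We assume that it is semisimple and identify it with its dual. We write $D^{\leq0}$ for complexes with no cohomology in positive degrees. Put
$$
\tg_I=\{(y,\xi)\in\caP_I\times\frg\mid \xi\in y\},\qquad \tg=\tg_\emptyset,
$$
and let $\mu_I:\tg\to\tg_I$ be the projection. We view $T^*\caB$ as a closed subvariety of $\tg$, and sheaves on $T^*\caB$ as sheaves on $\tg$.

The following facts are standard; see \cite{BM,BR}. The variety $\tg_I$ is smooth with trivial canonical bundle, and $\mu_I$ is projective and surjective. The fiber product $\tg\times_{\tg_I}\tg$ has dimension $\dim\frg$. Finally,
\begin{equation}\label{free}
R\mu_{I*}\caO_{\tg}\cong\caO_{\tg_I}\otimes_{\bbC[\frh]^{W_I}}\bbC[\frh],
\end{equation}
where $\bbC[\frh]$ acts through the natural map $\tg\to\frh$.

Define a functor on the bounded derived category of coherent sheaves on $\tg$ by
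$$
R_I=L\mu_I^*\circ R\mu_{I*}.
$$
Its kernel is the structure sheaf of $\tg\times_{\tg_I}\tg$. For $I=\{\alpha\}$, we write $\alpha$ in place of $I$. Let $T_\alpha$ be the functor on the bounded derived category of $T^*\caB$ whose kernel is the structure sheaf of the classical fiber product
$$
Z_\alpha=T^*\caB\times_{\tg_\alpha}T^*\caB.
$$

\begin{lemma}\label{lemma-triangle}
For a coherent sheaf $\caG$ on $T^*\caB$, there is a distinguished triangle
$$
\caG\to R_\alpha\caG\to T_\alpha\caG\to\caG[1].
$$
\end{lemma}

\begin{proof}
Consider a point $(\frb',\frb,\xi)$ of $(\caB\times_{\caP_\alpha}\caB)\times_{\caB}T^*\caB$. Let $z'$ and $z$ be local coordinates of $\frb'$ and $\frb$ on their common projective line. The image of $\xi$ in the corresponding $\mathfrak{sl}_2$ is
$$
t\begin{pmatrix}z&-z^2\\1&-z\end{pmatrix}
$$
for some scalar $t$. The condition $\xi\in\frb'$ reads $t(z-z')^2=0$. So $\tg\times_{\tg_\alpha}T^*\caB$ is this hypersurface. It has the expected dimension, and its structure sheaf is the kernel of the restriction of $R_\alpha$ to $T^*\caB$.

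The root $\alpha$, pulled back from $\frh$ through the first factor, equals $\pm2t(z-z')$. It cuts out $Z_\alpha$. Its annihilator is generated by $z-z'$, so the ideal of $Z_\alpha$ is isomorphic to the structure sheaf of the diagonal of $T^*\caB$. The resulting exact sequence of kernels gives the triangle.
\end{proof}

The next lemma is a coherent version of a familiar property of Soergel bimodules \cite{So}.

\begin{lemma}\label{lemma-summand}
Let $s_{\alpha_1}\cdots s_{\alpha_N}$ be a reduced expression of the longest element $w_I$ of $W_I$. There are natural transformations
$$
R_I\xrightarrow{\ a\ }R_{\alpha_1}\cdots R_{\alpha_N}\xrightarrow{\ b\ }R_I
$$
such that $b\circ a$ is an isomorphism over an open neighborhood $U$ of $0$ in $\frg$.
\end{lemma}

\begin{proof}
Put $\Sigma=\tg\times_{\tg_I}\tg$. The kernel $\caK$ of $R_{\alpha_1}\cdots R_{\alpha_N}$ is the direct image of the structure sheaf of the derived fiber product
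$$
\Sigma'=\tg\times_{\tg_{\alpha_1}}\tg\times_{\tg_{\alpha_2}}\cdots\times_{\tg_{\alpha_N}}\tg
$$
under the projection to the two outer factors. This projection factors through $\Sigma$, which gives a map $a:\caO_\Sigma\to\caK$.

Let $\Sigma^\circ\subset\Sigma$ be the open set where the two Borel subalgebras $\frb_0$, $\frb_N$ are in relative position $w_I$. Such a pair is joined by a unique gallery of type $(\alpha_1,\dots,\alpha_N)$, and every member of the gallery contains $\frb_0\cap\frb_N$. So over $\Sigma^\circ$ the classical fiber product underlying $\Sigma'$ is isomorphic to $\Sigma^\circ$. It has the expected dimension $\dim\frg$, so there is no derived structure there. Hence $a$ is an isomorphism over $\Sigma^\circ$.

Let $\mathbb D=R\mathcal{H}om(-,\caO)[\dim\frg]$ on $\tg\times\tg$. The scheme $\Sigma$ is a fiber product, of the expected dimension, of smooth varieties with trivial canonical bundles. Therefore $\mathbb D\caO_\Sigma\cong\caO_\Sigma$, and the same holds for the kernel of each $R_\alpha$. By Grothendieck duality, $\mathbb D$ commutes with the convolution of these kernels. So $\mathbb D\caK\cong\caK$. Put $b=\mathbb Da:\caK\to\caO_\Sigma$.

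The composite $b\circ a$ is multiplication by a regular function on $\Sigma$ which has no zero on $\Sigma^\circ$. The fiber of $\Sigma$ over $0\in\frg$ has underlying variety $\caB\times_{\caP_I}\caB$. This variety is connected and projective, and it meets $\Sigma^\circ$. So the function has no zero on it. As $\Sigma\to\frg$ is proper, the function is invertible over a neighborhood of $0$.
\end{proof}

We now relate $T_\alpha$ to Hodge modules. Let $p_1,p_2$ be the projections from $Y=\caB\times_{\caP_\alpha}\caB$, let $\Delta\subset Y$ be the diagonal, and let $k$ be the inclusion of its complement. The intertwining functor of Beilinson and Bernstein \cite{BB} is
$$
I_\alpha\caN=p_{1*}k_*k^*p_2^*\caN,
$$
where $p_2^*$ is normalized to be exact. It sends $\MHM(\caD_\lambda)$ to complexes of mixed Hodge modules with twist $s_\alpha\lambda$. These complexes lie in $D^{\leq0}$, since $p_1\circ k$ is affine. Put $I^0_\alpha=H^0I_\alpha$. Part (i) below is a rank one case of the comparison studied in \cite{Ta,DM2}. We include the calculation to fix the normalization.

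\begin{lemma}\label{lemma-intertwining}
Let $\caN\in\MHM(\caD_\lambda)$ and $c=\langle\lambda,\alpha^\vee\rangle$.
\begin{itemize}
\item[(i)] If $-1<c\leq0$, then $H^m(T_\alpha\Gr\caN)\cong\Gr H^m(I_\alpha\caN)$ for all $m$.
\item[(ii)] If $\lambda$ is dominant and $c=0$, there is a morphism of mixed Hodge modules $I^0_\alpha\caN\to\caN$ which is surjective on global sections.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $\sigma$ be an equation of $\Delta$. On $Y\setminus\Delta$, the passage from the twist $\lambda$ on the second factor to the twist $s_\alpha\lambda$ on the first is multiplication by $\sigma^{-c}$, together with a line bundle independent of $c$. Locally $Y$ is the product of $\caB$ and a line with coordinate $\sigma$, and $p_2$ is the projection. So $k_*k^*p_2^*\caN$ is locally the external product of $\caN$ with $k_*\sigma^{-c}$.

Since $0\leq-c<1$, the Hodge filtration of $k_*\sigma^{-c}$ is given by $F_m=\sigma^{-c-m-1}\caO$ for $m\geq0$. Thus the associated graded of the kernel of $I_\alpha$ does not depend on $c$. It is generated by its lowest piece, subject to the single relation $t(z-z')=0$ in the coordinates of Lemma \ref{lemma-triangle}. The lowest piece is $\caO(\Delta)\otimes\omega_{Y/\caP_\alpha}^{1/2}\cong\caO_Y$. So this associated graded is $\caO_{Z_\alpha}$. The claim now follows from Laumon's formula for the associated graded of a filtered direct image \cite{La}, and Saito's theorem that projective direct images are strict \cite{Sa}.

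(ii) When $c=0$, the residue along $\Delta$ gives a distinguished triangle
$$
p_{1*}p_2^*\caN\to I_\alpha\caN\to\caN\to p_{1*}p_2^*\caN[1].
$$
By base change, the cohomology modules of the first term are pulled back from $\caP_\alpha$, up to the twist. On the fibers of $\pi_\alpha$ they are sums of copies of $\caO(-1)$, so they have no global sections. The cokernel of $I_\alpha^0\caN\to\caN$ embeds in one of them. It remains to use that $\Gamma$ is exact for dominant $\lambda$.
\end{proof}

The last lemma of this section lowers the twist of a Hodge module at the cost of a module with smaller support.

\begin{lemma}\label{lemma-divisor}
Let $\caM\in\MHM(\caD_\lambda)$ be non-zero, and let $\varphi\neq0$ be dominant integral. There is an exact sequence
$$
0\to\caM_D\to\caM^{(0)}\to\caM\to0
$$
in $\MHM(\caD_\lambda)$, with $\caM_D$ zero or of smaller support dimension than $\caM$, such that the following holds. For each $0<s<1$ there is $\caM^{(s)}\in\MHM(\caD_{\lambda-s\varphi})$, supported in the support of $\caM$, with $\Gr\caM^{(s)}\cong\Gr\caM^{(0)}$.
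\end{lemma}

\begin{proof}
Let $f$ be a general section of $\caO(\varphi)$. This bundle is globally generated. By Bertini's theorem, the divisor $D$ of $f$ is smooth and transverse to a Whitney stratification adapted to $\caM$. Let $j$ be the inclusion of its complement, and put $\caM^{(s)}=j_!f^{-s}j^*\caM$.

By transversality, $\caM^{(0)}\to\caM$ is surjective, and its kernel is supported on the intersection of $D$ with the support of $\caM$. Transversality also gives $j_!f^{-s}j^*\caM=j_*f^{-s}j^*\caM$ for $0<s<1$. By Theorem \ref{thm-DV-semi}, the isomorphism class of $\Gr\caM^{(s)}$ is then locally constant on $[0,1)$, hence constant.
\end{proof}

\section{Proof of the generation theorem}

Let $\caC$ be the smallest class of bounded coherent complexes on $\tg$ which is closed under isomorphisms, extensions and the shift $[1]$, and which contains $\Gr\caN$ for every mixed Hodge module $\caN$ with \emph{regular} dominant twist.

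\begin{lemma}\label{lemma-class}
Let $\caH\in\caC$. Then $\caH$ and $R\Gamma(\caH)$ lie in $D^{\leq0}$, and the map
$$
H^0R\Gamma(\caH)\otimes\caO_{\tg}\to H^0(\caH)
$$
is surjective.
\end{lemma}

\begin{proof}
For $\caH=\Gr\caN$ this is Theorem \ref{thm-DV-vanishing}. The three properties clearly pass from $\caH$ to $\caH[1]$. Suppose that they hold for the outer terms of a distinguished triangle $\caH_1\to\caH\to\caH_2$. The first two then hold for $\caH$. Moreover, the sequence
$$
H^0(\caH_1)\to H^0(\caH)\to H^0(\caH_2)\to0
$$
is exact, and so is the corresponding sequence for $H^0R\Gamma$. This gives the third.
\end{proof}

\begin{prop}\label{prop-stable}
The class $\caC$ is stable under $R_\alpha$ for every $\alpha\in\Pi$.
\end{prop}

\begin{proof}
By Lemma \ref{lemma-triangle}, it suffices to show that $T_\alpha\Gr\caM\in\caC$ whenever $\caM$ has regular dominant twist $\lambda$. Put $c=\langle\lambda,\alpha^\vee\rangle>0$. We use induction on the dimension of the support of $\caM$ and then on $\lceil2c\rceil$. The case $\caM=0$ is trivial.

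Apply Lemma \ref{lemma-divisor} with $\varphi=\varpi_\alpha$. For each $0<s<1$ we get a distinguished triangle
$$
T_\alpha\Gr\caM^{(s)}\to T_\alpha\Gr\caM\to T_\alpha\Gr\caM_D[1].
$$
The last term is in $\caC$ by induction. So it suffices to find one $s$ for which the first term is in $\caC$.

If $c>1/2$, take $s=1/2$. The twist $\lambda-s\varpi_\alpha$ is regular dominant, and $\lceil2c\rceil$ has dropped by one. So induction applies.

If $c\leq1/2$, take $s=c+\epsilon$ with $\epsilon>0$ small. The twist $\lambda'=\lambda-s\varpi_\alpha$ has $\langle\lambda',\alpha^\vee\rangle=-\epsilon$, and $s_\alpha\lambda'=\lambda'+\epsilon\alpha$ is regular dominant. By Lemma \ref{lemma-intertwining}(i), the complex $T_\alpha\Gr\caM^{(s)}$ lies in $D^{\leq0}$, and its cohomology sheaves are associated gradeds of Hodge modules with twist $s_\alpha\lambda'$. So it is in $\caC$.
\end{proof}

\noindent\emph{Proof of Theorem \ref{thm-generation}.}
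First assume that $\lambda$ is regular. Put $\caG=\Gr\caM$ and $\caV=R\mu_{I*}\caG$. By \eqref{relative-vanishing}, $\caV$ is a sheaf. By Proposition \ref{prop-stable},
$$
\caH=R_{\alpha_1}\cdots R_{\alpha_N}\caG\in\caC.
$$
By Lemma \ref{lemma-summand}, the map $b$ induces a surjection
$$
H^0(\caH)\to H^0(R_I\caG)=\mu_I^*\caV
$$
over $U$. So Lemma \ref{lemma-class} shows that $\mu_I^*\caV$ is generated over $U$ by the image of $H^0R\Gamma(R_I\caG)$. The projection formula and \eqref{free} give
$$
H^0R\Gamma(R_I\caG)=\Gamma(\caV)\otimes_{\bbC[\frh]^{W_I}}\bbC[\frh].
$$
Hence $\mu_I^*\caV$ is generated over $U$ by the pullbacks of the global sections of $\caV$. Since $\mu_I$ is surjective, the cokernel of $\Gamma(\caV)\otimes\caO_{\tg_I}\to\caV$ vanishes over $U$. This cokernel is graded, so its support is a closed conical set. It is therefore zero.

The direct image of $\caV$ on $\caP_I$ is $\pi_{I*}\Gr\caM$. The direct image of $\caO_{\tg_I}$ is a quotient of $S(\frg)\otimes\caO_{\caP_I}$, and $S(\frg)$ preserves global sections. Thus $\pi_{I*}\Gr\caM$ is globally generated over $\caO_{\caP_I}$, and so is each of its graded pieces.

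Now let $\lambda$ be singular. Let $J$ be the set of simple roots orthogonal to $\lambda$, and put $\varphi=\sum_{\alpha\in J}\varpi_\alpha$. Take $\caM^{(0)}$ and $\caM^{(\epsilon)}$ from Lemma \ref{lemma-divisor}, with $\epsilon>0$ small. Choose a reduced expression $w_J=s_{\beta_m}\cdots s_{\beta_1}$, and put
$$
\caM_1=I^0_{\beta_m}\cdots I^0_{\beta_1}\caM^{(0)},\qquad
\caM_2=I^0_{\beta_m}\cdots I^0_{\beta_1}\caM^{(\epsilon)}.
$$
In the first chain, every twist equals $\lambda$. In the second, the twist to which $I^0_{\beta_r}$ is applied pairs with $\beta_r^\vee$ to
$$
-\epsilon\langle\varphi,s_{\beta_1}\cdots s_{\beta_{r-1}}\beta_r^\vee\rangle\in(-1,0).
$$
So Lemma \ref{lemma-intertwining}(i) applies at every step of both chains, and $\Gr\caM_1\cong\Gr\caM_2$. The twist $\lambda-\epsilon w_J\varphi$ of $\caM_2$ is regular dominant. By the first part of the proof, $\pi_{I*}\Gr\caM_1$ is globally generated.

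Lemma \ref{lemma-intertwining}(ii) gives a morphism $\caM_1\to\caM^{(0)}\to\caM$ which is surjective on global sections. It is surjective because $\caM$ is generated by global sections. By \eqref{relative-vanishing}, $\pi_{I*}\Gr\caM$ is a quotient of $\pi_{I*}\Gr\caM_1$, and the theorem follows.
\hfill\qed

\section{Proof of the unitarity criterion}

Let $Z$ be as in Theorem \ref{thm-main}, and put $X=\caL_S(Z)$. We use the notation $y$, $C$, $\caM_L$, $\caM'$, $\caM$ of Section \ref{sec-coho-ind}. Since $X\neq0$, the irreducible module $\caM$ is generated by global sections, and it is the module which defines the Hodge filtration of $X$. Put
$$
{\rm Gen}(Z)=\Gr Z/(\frl\cap\frp)\Gr Z,\qquad \delta=\textstyle\bigwedge^{\rm top}(\fru\cap\frp).
$$

\begin{prop}\label{prop-evaluation}
There is a surjection
$$
{\rm ev}:\Gr X\to{\rm Gen}(Z)\otimes\delta
$$
which is graded up to a shift, is $L\cap K$-equivariant, and vanishes on $(\overline{\fru}\cap\frk)\cdot\Gr X$, where $\overline{\fru}\cap\frk$ acts through $K$. If $X$ is Hermitian, then so is $Z$, and ${\rm ev}$ intertwines their involutions $\theta$ up to a sign.
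\end{prop}

\begin{proof}
Put $\caV=\mu_{I*}\Gr\caM$. We compute its fiber at the point $(y,0)$ of $\tg_I$.

The normal space to $C$ at $y$ is $\frg/(\overline{\frq}+\frk)\cong\fru\cap\frp$. The Hodge filtration of a direct image under a closed embedding is the convolution of the original filtration with the order filtration in the normal directions. So, up to a shift, $\Gr\caM$ is the pullback of $\Gr\caM'$ under
$$
T^*\caB|_{\pi_I^{-1}(C)}\to T^*\pi_I^{-1}(C),
$$
tensored with the determinant of the normal bundle. By $K$-equivariance, $\Gr\caM'$ is induced from $\Gr\caM_L$. Along $\caB_L$, the action of $\fru$ gives a splitting
$$
T\caB|_{\caB_L}=T\caB_L\oplus(\caO_{\caB_L}\otimes\fru),
$$
which is compatible with $L\cap K$ and with $\theta$. Consequently
$$
\Gr\caM|_{\caB_L}\cong\Gr\caM_L\otimes S(\fru\cap\frp)\otimes\delta .
$$
The sheaf $\Gr\caM$ is $K$-equivariant and lives over the single orbit $C$. So its direct image commutes with restriction to $y$. By Theorem \ref{thm-DV-vanishing}(i) for $\frl$, the fiber of $\pi_{I*}\Gr\caM$ at $y$ is
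$$
\Gr Z\otimes S(\fru\cap\frp)\otimes\delta.
$$
The functions on the fiber of $\tg_I$ over $y$ form $S(\frg/\overline{\fru})=S(\frl\oplus\fru)$. Here $\frl\cap\frp$ acts on $\Gr Z$, the space $\fru\cap\frp$ acts by multiplication, and the $\frk$-parts act by zero. Hence the fiber of $\caV$ at $(y,0)$ is ${\rm Gen}(Z)\otimes\delta$.

Let ${\rm ev}$ be the evaluation of global sections at this point. It is surjective by Theorem \ref{thm-generation}. It is graded and equivariant for the stabilizer of $y$ in $K$. An element of the center of $\frl\cap\frk$ which defines $\frq$ acts on the target by a scalar, and it acts on $\overline{\fru}\cap\frk$ with non-zero eigenvalues. So $\overline{\fru}\cap\frk$ acts on the target by zero.

Finally, suppose that $\theta^*\caM\cong\caM$. Since $\theta$ fixes $y$, this isomorphism induces $\theta^*\caM_L\cong\caM_L$. Thus $Z$ is Hermitian. All the identifications above are compatible with $\theta$, which acts on $\delta$ by a sign.
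\end{proof}

\noindent\emph{Proof of Theorem \ref{thm-main}.}
The implication (i)$\Rightarrow$(ii) is Theorem 1.3 of \cite{Vog84}, and (i)$\Rightarrow$(iii) is clear.

Suppose that $Z$ is Hermitian but not unitary. By Theorem \ref{thm-DV-unitary}, both $\Gr^+Z$ and $\Gr^-Z$ are non-zero. They are finitely generated graded $S(\frl\cap\frp)$-modules. By Nakayama's lemma, both summands of the induced decomposition
\begin{equation}\label{both-signs}
{\rm Gen}(Z)={\rm Gen}^+(Z)\oplus{\rm Gen}^-(Z)
\end{equation}
are non-zero.

Assume (ii). Then $Z$ is Hermitian by Proposition \ref{prop-evaluation}. By Theorem \ref{thm-DV-unitary}, $(-1)^p\theta$ acts on $\Gr_pX$ by a sign independent of $p$. Since ${\rm ev}$ is surjective, the same holds for ${\rm Gen}(Z)$. So one summand in \eqref{both-signs} is zero, and $Z$ is unitary.

Assume (iii). By Proposition \ref{prop-evaluation}, ${\rm Gen}(Z)\otimes\delta$ is a quotient of the $\overline{\fru}\cap\frk$-coinvariants of a representation of $K$. So every $L\cap K$-type of ${\rm Gen}(Z)$ is in the bottom layer. If $Z$ were not unitary, then by \eqref{both-signs} both $\Gr^+Z$ and $\Gr^-Z$ would contain a bottom layer type. By Theorem \ref{thm-DV-unitary}, the form would be indefinite on the bottom layer. This contradicts (iii).
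\hfill\qed

\begin{example}
Generation on $\caB$ alone would not suffice for this argument. Let $Z$ be the three-dimensional representation of $SL(2,\bbR)$. Then $\Gr\caM_L=\caO(2)$ is concentrated in one degree, and $\Gr Z$ has a basis $u^2$, $uv$, $v^2$ of $\theta$-eigenvectors. The sections $u^2$ and $v^2$ have the same sign and already generate $\caO(2)$. The non-unitarity of $Z$ is visible only in $uv$, which vanishes at both $\theta$-fixed points of $\caB_L$. Theorem \ref{thm-generation} ensures that such a section also comes from $X$.
\hfill\qed
\end{example}

\section{The strings in the unitary dual}

\noindent\emph{Proof of Theorem \ref{thm-dual}.}
The module $\pi_{L(x)}$ is irreducible and weakly good, has real infinitesimal character, and induces to $\pi\neq0$. So Theorem \ref{thm-main} gives the first assertion of (i). It follows that the map in (i) is surjective. Its values are irreducible and unitary by \eqref{duality} and Theorem \ref{thm-main}.

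Suppose that $\pi=\caL_S(Z)$ for a pair $(\frq,Z)$ as in (i). By \eqref{duality}, the irreducible $\caD_\Lambda$-module attached to $\pi$ is $i_*\caM'$. Since $Z$ is fully supported, the support of $\pi$ is the type of $\frq$. Thus $(\frq,Z)$ is $K$-conjugate to $(\frq(x),\pi_{L(x)})$. This proves injectivity.

For (ii), we use Theorem 1.1 of \cite{DM1}. It says that an irreducible unitary module, whose real dominant infinitesimal character exceeds $1$ on some simple coroot, is induced in the weakly good range from a proper Levi subgroup. The module $\pi_{L(x)}$ is unitary by (i). It is fully supported, so it is not induced in this way. Its infinitesimal character is $\Lambda-\rho(\fru)$, and $\rho(\fru)$ vanishes on the coroots of $\frl$. This proves (ii).

The count in \cite[Section 5]{D} makes two assumptions. One is Conjecture 2.6 of that paper, which is a special case of (i). The other is the binary condition: for a unitary module with integral infinitesimal character, the coordinates of $\Lambda$ on the support are $0$ or $1$. This is a special case of (ii).
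\hfill\qed

\begin{rmk}
Fix $\frq$ and an irreducible fully supported $Z$ with real infinitesimal character. Let $\chi$ run over the unitary characters of $L$ with real infinitesimal character such that $Z\otimes\chi$ is weakly good. The non-zero modules $\caL_S(Z\otimes\chi)$ form a \emph{string}. Theorem \ref{thm-main} says that either all members of a string are unitary or none is. In particular, no non-unitary string has a unitary member on a wall.
\end{rmk}

\section{Cancellation in Dirac cohomology}

\noindent\emph{Proof of Theorem \ref{thm-cancellation}.}
The identity component of $G$ is $G_0=Sp(14,\bbR)/\{\pm1\}$, with maximal compact subgroup $K_0=U(7)/\{\pm1\}$. The other component contains an element $g\in K$ which acts on $U(7)$, and on the real form $S^2\bbC^7$ of $\frp$, by complex conjugation. Since $\dim_\bbC S^2\bbC^7=28$ is even, $g$ preserves the orientation. So $\widetilde K$ preserves the two half-spin modules, and $H_D^\pm$ are $\widetilde K$-modules. Conjugation by $g$ sends each $\widetilde K_0$-type to its contragredient.

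We use the standard coordinates for $U(7)$. For a vector $v$, let $E(v)$ be the virtual $\widetilde K_0$-type given by the Weyl character formula at the parameter $v$. It is alternating in the coordinates of $v$. When these are strictly decreasing, it is the irreducible type with infinitesimal character $v$.

Let $\frq$ be defined by $H=(1,1,1,1,-1,-1,-1)$. Its Levi subgroup in $Sp(14,\bbR)$ is $U(4,3)$, and $\rho(\fru)=4H$. Put
$$
\lambda=-2H,\qquad X=A_\frq(\lambda).
$$
Since $\lambda+\rho(\fru)=2H$, the parameter is in the weakly fair range. So $X$ is unitary \cite{Vog84}. The nilradical $\fru$ is abelian, and the moment map for the cotangent bundle of the corresponding Lagrangian Grassmannian is birational onto a normal variety. Therefore $X$ is irreducible or zero; see \cite{Vog88} and \cite[Chapter VIII]{KV}. The coordinates of $\lambda$ are even, so $-1$ acts trivially and $X$ is a module for $G_0$.

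The Dirac index of a weakly fair $A_\frq(\lambda)$ is, up to an overall sign,
$$
\sum_w\det(w)\,E(w(\lambda+\rho)),
$$
where $w$ runs over representatives for the cosets of the Weyl group of $L\cap K$ in that of $L$; see \cite{MPV,DW}. In our case this gives
\begin{equation}\label{index}
\pm\DI(X)=\sum_{A}{\rm sgn}(A)\,E(a_1,a_2,a_3,a_4,-b_1,-b_2,-b_3).
\end{equation}
Here $A=\{a_1>\dots>a_4\}$ runs over the four-element subsets of $\{5,4,3,2,1,0,-1\}$, and $b_1>b_2>b_3$ are the remaining elements. The sign ${\rm sgn}(A)$ is that of the permutation which sorts $(a_1,\dots,a_4,b_1,b_2,b_3)$ into decreasing order.

A term is non-zero if and only if $A$ contains both or neither of $1$ and $-1$. Its $\widetilde K_0$-type then determines $A\cap\{5,4,3,2\}$, and hence determines $A$. So there is no cancellation within \eqref{index}. We record four coefficients.
\begin{center}
\begin{tabular}{l|c|c|c}
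$v$ & $A$ & ${\rm sgn}(A)$ & coefficient of $E(v)$\\
\hline
$v_1=(5,1,0,-1,-2,-3,-4)$ & $\{5,1,0,-1\}$ & $-1$ & $+1$\\
$v_1^*=(4,3,2,1,0,-1,-5)$ & $\{4,3,2,0\}$ & $-1$ & $-1$\\
$v_2=(5,4,3,2,1,0,-1)$ & $\{5,4,3,2\}$ & $+1$ & $-1$\\
$v_2^*=(1,0,-1,-2,-3,-4,-5)$ & none & & $0$
\end{tabular}
\end{center}
The type $E(v_i^*)$ is the contragredient of $E(v_i)$.

In particular $X\neq0$. The last two rows show that $X$ and its conjugate $X^g$ have different indices, so they are not isomorphic. Hence the module $\pi$ induced from $G_0$ to $G$ by $X$ is irreducible and unitary. Moreover,
$$
H_D^\pm(\pi)={\rm Ind}_{\widetilde K_0}^{\widetilde K}H_D^\pm(X).
$$
By the first two rows, $E(v_1)$ and $E(v_1^*)$ occur in $H_D(X)$ with opposite parities. They are conjugate under $g$, so they induce the same $\widetilde K$-type. This type occurs in both $H_D^+(\pi)$ and $H_D^-(\pi)$.

On the other hand, the restriction of $\DI(\pi)$ to $\widetilde K_0$ is $\DI(X)+\DI(X)^g$. By the last two rows, $E(v_2)$ has coefficient $\pm1$ in it. So $\DI(\pi)\neq0$.
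\hfill\qed

\end{document}
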